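\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\def\N{\mathbb N}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}\def\E{\mathbb E}
\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cK{\mathcal K}\def\cN{\mathcal N}\def\cP{\mathcal P}
\def\om{\omega}\def\sg{\sigma}\def\Sg{\Sigma}\def\ep{\varepsilon}
\def\HD{\mathrm{HD}}

\begin{document}
\title[Dimension of observables]{Dimension of observables for Smale systems, continued fractions and surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
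We study the distribution of one given smooth observable with respect to an arbitrary ergodic measure of a two-dimensional hyperbolic system. For Smale systems over countable alphabets we prove that this distribution has the largest possible dimension, unless an explicit resonance occurs along both stable and unstable fibers. No Gibbs property, product structure or genericity is assumed. As a first application, the Doeblin--Lenstra law of every ergodic measure of the Gauss map with finite Lyapunov exponent is exact dimensional, of dimension $\min\{1,2h/\chi\}$. We then treat all ergodic measures $\mu$ of positive entropy of $C^2$ surface diffeomorphisms, where the only obstruction is a degeneracy of the web formed by the iterates of the observable. For every H\'enon map, every standard map and every such $\mu$, the distribution of the coordinate $x$ has information and packing dimension $\min\{1,\HD(\mu)\}$.
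\end{abstract}
\maketitle

\textbf{MSC 2020:} 37C45, 37D25, 28A80, 11K50, 37A35.

\textbf{Keywords:} Smale systems, exact dimensionality, projections, conditional measures, natural extensions, Doeblin--Lenstra law, H\'enon maps.

\section{Introduction}

In this paper we compute the dimension of the distribution of a given observable, for arbitrary ergodic measures of two-dimensional hyperbolic systems. Mihailescu and Urba\'nski introduced Smale endomorphisms over countable alphabets and studied the exact dimensionality of their equilibrium measures in \cite{MU1}, \cite{MU2}. Their main arithmetic application concerns the approximation coefficients
$$
\Theta_n(x)=q_n^2\left|x-\frac{p_n}{q_n}\right|
$$
of continued fractions. These are the values of a single function along an orbit of the natural extension of the Gauss map. Their limiting distribution is therefore the image $g_*\mu$ of an invariant measure under a fixed function $g$. The same object appears whenever a dimension is read from a scalar time series \cite{ER}. One expects that
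\begin{equation}\label{expected}
\dim g_*\mu=\min\{1,\dim\mu\}.
\end{equation}

Formula \eqref{expected} holds for almost every $g$ \cite{SY}, \cite{HK}, but this says nothing about a prescribed observable. For prescribed $g$, such formulas were proved by Moreira \cite{Mo} for products of regular Cantor sets, and by Hochman and Shmerkin \cite{HS} for products of Gibbs measures and of $\times2$- and $\times3$-invariant measures. Self-similar and self-conformal versions are in \cite{Ba}, \cite{BKPW}, \cite{Py}. Algom, Rodriguez Hertz and Wang \cite{ARW} recently obtained absolute continuity for convolutions of nonlinear self-conformal measures. These results use a product, self-similar or Gibbs structure. A general hyperbolic measure is a product only in the asymptotic sense of \cite{BPS}, and the hyperbolicity need not be uniform. Here we prove \eqref{expected} in this generality.

First, in Section \ref{background} we define Smale systems and recall two results that we need. The main one is Wu's theorem \cite{Wu} that a measure with uniform entropy dimension has at most countably many exceptional projections.

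Then, in Section \ref{main} we prove the general result, Theorem \ref{general}. At small scales the measure is close to a product of two fiber measures, and $g$ is close to a linear projection. By Wu's theorem such a product has only countably many bad slopes. The difficulty is that the product depends on the point, and so could be adapted to the slope of $g$ at that point. We show that, once the past is given, the small-scale products become independent of the slope. The conditional measure on the unstable fiber then plays the role of the random parameter in Marstrand's theorem. The passage from small scales to dimension is a variant of the local entropy averages of \cite{HS}.

In Section \ref{gauss} we apply this to the natural extension of the Gauss map. For every ergodic measure with finite Lyapunov exponent, every $C^3$ observable with non-vanishing partial derivatives satisfies \eqref{expected} (Theorem \ref{gaussthm}). This gives the dimension of the Doeblin--Lenstra law (Corollary \ref{DL}), and a version of Moreira's formula for arbitrary compact invariant sets (Corollary \ref{sets}).

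Next, in Section \ref{surfaces} we consider all ergodic measures of positive entropy of surface diffeomorphisms. Theorem \ref{diffeo} gives a criterion for \eqref{expected} in terms of the cross-ratios of the covectors $d(g\circ f^n)$. For analytic maps and observables, \eqref{expected} holds for all these measures at once, unless the level foliation of $g$ is periodic or all the measures have the same Lyapunov gap (Theorem \ref{analytic}). For H\'enon maps and standard maps there is no exception at all (Corollary \ref{henon}).

For the Gauss map and for area preserving maps we obtain exact dimensionality of $g_*\mu$. For dissipative maps we prove that the pointwise dimension converges in probability. This determines the information and packing dimensions, but leaves the Hausdorff dimension open. We do not address absolute continuity.

\section{Background on Dimension and Smale Systems}\label{background}

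\subsection{Notions from dimension theory}
Balls are closed. For a probability measure $\lambda$ on $\R$ put
$$
d_\lambda(x,r)=\frac{\log\lambda(B(x,r))}{\log r}.
$$
The measure is \emph{exact dimensional}, of dimension $\alpha$, if $d_\lambda(x,r)\to\alpha$ a.e.\ as $r\to0$. We say that it has \emph{dimension $\alpha$ in probability} if $\limsup_{r\to0}d_\lambda(x,r)\le\alpha$ a.e.\ and $d_\lambda(\cdot,r)\to\alpha$ in probability. For compactly supported $\lambda$, the packing dimension and the information (entropy) dimension are then equal to $\alpha$.

If $\lambda$ is a Lipschitz image of a measure carried by a set of packing dimension $\delta$, then $\limsup_{r\to0}d_\lambda(x,r)\le\min\{1,\delta\}$ a.e. So only the lower bound in \eqref{expected} is at issue.

Let $\cD_k$ be the partition into dyadic cubes of side $2^{-k}$. For a compactly supported probability $\nu$, let $H_{k,L}(x)$ be the entropy of $\nu(\,\cdot\,|\cD_k(x))$ with respect to $\cD_{k+L}$, divided by $L\log2$. Following \cite{Ho}, $\nu$ has \emph{uniform entropy dimension} $\delta$ if
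$$
\lim_{L\to\infty}\limsup_{n\to\infty}\frac1n\sum_{k<n}\int|H_{k,L}-\delta|\,d\nu=0.
$$
This dimension is additive under products.

\begin{thm}[Wu \cite{Wu}]\label{wu}
If a probability measure on $\R^2$ has uniform entropy dimension $\delta$, then its orthogonal projections $\varrho$, in all but countably many directions, satisfy
$$
\limsup_{r\to0}d_\varrho(x,r)\ge\min\{1,\delta\}\quad\text{for $\varrho$-a.e. }x.
$$
\end{thm}

\begin{thm}[Bourgain \cite{Bo}]\label{bourgain}
If $S$ is an invertible probability preserving map and $A,B$ are bounded, then $\frac1n\sum_{k<n}(A\circ S^k)(B\circ S^{-k})$ converges a.e.
\end{thm}

\subsection{Smale systems of countable type}
Let $E$ be a countable set and $\sg$ the shift on $E^\Z$, with the usual metric. The \emph{past} of $\om$ is $(\om_k)_{k<0}$ and its \emph{future} is $(\om_k)_{k\ge0}$. Denote by $[\om,\om']$ the sequence with the past of $\om$ and the future of $\om'$. Let $\Sg\subset E^\Z$ be a $\sg$-invariant Borel set which is closed under this operation.

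The next definition is a planar, time-symmetric version of the Smale spaces of \cite{MU1}, \cite{MU2}, written in coordinates that linearize the fiber maps.

\begin{dfn}\label{smale}
A \emph{Smale system} consists of bounded uniformly continuous maps
$$
\pi,e^u,e^s:\Sg\to\R^2,\qquad \xi,\eta:\Sg\to\R,
$$
with $e^u,e^s$ linearly independent, such that the following hold for some $C>0$, $\theta\in(0,1)$ and some sequence $\ep_j\to0$.
\begin{itemize}
\item[(a)] $\xi(\om)=b(\om)+a(\om)\xi(\sg\om)$, where $a\ne0$ and $b$ depend only on $(\om_k)_{k\le0}$.
\item[(b)] The products $a_n=\prod_{k=0}^{n-1}a\circ\sg^k$ satisfy $|a_n|\le C\theta^n$. If $n\ge0$ and $\om_k=\om'_k$ for $-n\le k\le0$, then $a(\om')/a(\om)$ is positive and $|\log(a(\om')/a(\om))|\le C\theta^n$.
\item[(c)] If $j\ge0$ and $\om_k=\om'_k$ for all $k<j$, then
$$
\big|\pi(\om')-\pi(\om)-(\xi(\om')-\xi(\om))e^u(\om)\big|\le\ep_j|\xi(\om')-\xi(\om)|.
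$$
\item[(d)] Conditions (a)--(c) hold for $\eta$ and $e^s$ with time reversed ($k\mapsto-1-k$). In particular $\eta(\om)=b'(\om)+a'(\om)\eta(\sg^{-1}\om)$, where $a',b'$ depend only on $(\om_k)_{k\ge-1}$. We put $a'_n=\prod_{k=0}^{n-1}a'\circ\sg^{-k}$.
\end{itemize}
\end{dfn}

Write $\tau_n=-\log|a_n|$, $\tau'_n=-\log|a'_n|$, $\tau=\tau_1$, $\tau'=\tau'_1$ and $\tau_{-n}=-\tau_n\circ\sg^{-n}$. By (b), an interval of given length contains boundedly many of the numbers $\tau_j(\om)$, and likewise for $\tau'_i(\om)$.

Throughout, $m$ is an ergodic $\sg$-invariant probability on $\Sg$ with
$$
H(\om_0)<\infty,\qquad\chi^u:=\int\tau\,dm<\infty,\qquad\chi^s:=\int\tau'\,dm<\infty.
$$
We call the system \emph{balanced} if, for some bounded Borel function $\beta$,
\begin{equation}\label{balanced}
\tau'\circ\sg=\tau+\beta\circ\sg-\beta\quad m\text{-a.e.}
\end{equation}

Let $\cF_n$ be the $\sg$-algebra generated by $(\om_k)_{k<n}$. Denote by $\nu^u_\om$ the conditional law of $\xi$ given the past, and by $\nu^s_\om$ that of $\eta$ given the future. By (a), the conditional law of $\xi$ given $\cF_j$ is the image of $\nu^u_{\sg^j\om}$ under an affine map of slope $a_j(\om)$. Put
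$$
\delta^u=\frac{H(\om_0|\cF_0)-H(\om_0|\cF_0,\xi)}{\chi^u},
$$
and define $\delta^s$ by reversing time. By (c), the past and $\xi$ determine $\pi$. Hence if $\pi$ is injective, then $\delta^u=h(m)/\chi^u$ and $\delta^s=h(m)/\chi^s$.

\subsection{Observables and resonance}
Fix $\om^*\in\Sg$ and write $\bar\om=[\om,\om^*]$. By (d), the limit
$$
\Delta^u(\om)=\lim_{i\to\infty}\big(\tau'_i(\om)-\tau'_i(\bar\om)\big)
$$
exists uniformly and is bounded. Define $\Delta^s$ by reversing time.

An \emph{observable} is a real $C^1$ function $g$ on a neighborhood of the closure of $\pi(\Sg)$. It is \emph{transverse} at $\om$ if $dg(e^u)$ and $dg(e^s)$ are non-zero at $\pi(\om)$. At such points we define the normalized slopes
$$
\ell^u_g=\log\left|\frac{dg(e^s)}{dg(e^u)}\right|-\Delta^u,\qquad
\ell^s_g=\log\left|\frac{dg(e^u)}{dg(e^s)}\right|-\Delta^s.
$$
Elsewhere we set them equal to $\infty$.

\begin{dfn}
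Let $g$ be transverse at $\om$. The point $\om$ is \emph{$u$-resonant} if $\ell^u_g(\om)$ is an atom of the conditional law of $\ell^u_g$ given the past of $\om$. It is \emph{$s$-resonant} if $\ell^s_g(\om)$ is an atom of the conditional law of $\ell^s_g$ given the future of $\om$. It is \emph{free} if at least one of these two properties fails.
\end{dfn}

\section{Projections of Ergodic Measures on Smale Systems}\label{main}

In this section we prove that $g$ loses no dimension at free points. The letter $C$ denotes constants that may change from line to line. Weak convergence of probability measures is metrized by the L\'evy--Prokhorov distance.

\subsection{Conditional measures in fibers}
For $t\ge0$, let $j_t(\om)$ be the least $j\ge1$ such that $|a_j|\le e^{-t}$ at all points which agree with $\om$ on $[0,j)$. Define $i_t(\om)$ in the same way from $a'_i$ and $[-i,0)$. Then $\tau_{j_t}\ge t$, $\tau'_{i_t}\ge t$, and $i_t,j_t\le C(1+t)$.

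\begin{lem}\label{stopping}
For every $\ep>0$ there are $D,\gamma>0$ with the following property. Let $m(\Omega)>1-\gamma$, and let $t$ run through $\N$ or through $(\log2)\N$. Then for a.e.\ $\om$, the conditions
$$
\tau_{j_t}\le t+D,\qquad\tau'_{i_t}\le t+D,\qquad\sg^{j_t}\om\in\Omega,\qquad\sg^{-i_t}\om\in\Omega
$$
hold for all $t$ outside a set of upper density at most $\ep$.
\end{lem}

\begin{proof}
By (b), $\tau_j$ oscillates by at most $C$ on a cylinder over $[0,j)$. So $j_t=j$ implies $\tau_{j-1}-C\le t\le\tau_j$, and this happens for at most $C(1+|\tau(\sg^{j-1}\om)|)$ values of $t$. By Birkhoff's theorem, the conditions on $j_t$ fail with upper density at most $C\int(1+|\tau|)\,dm$, where the integral is over $\{\tau>D-C\}\cup\sg^{-1}(\Sg\setminus\Omega)$. This is small for large $D$ and small $\gamma$. The case of $i_t$ is symmetric.
\end{proof}

The next lemma adapts arguments of Feng and Hu \cite{FH} and of Hochman \cite{Ho}.

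\begin{lem}\label{fibers}
For a.e.\ $\om$, the measure $\nu^u_\om$ is exact dimensional of dimension $\delta^u$, and has uniform entropy dimension $\delta^u$. The same holds for $\nu^s_\om$ and $\delta^s$.
\end{lem}

\begin{proof}
Let $r_0$ exceed the diameter of $\xi(\Sg)$, and put $B_n(\om)=B(\xi(\om),r_0|a_n(\om)|)$. For $e\in E$ let $\nu^e_\om(\cdot)=m(\om_0=e,\ \xi\in\cdot\,|\cF_0)$. Set
$$
I=-\log m(\om_0|\cF_0),\qquad w_n(\om)=-\log\frac{\nu^{\om_0}_\om(B_n(\om))}{\nu^u_\om(B_n(\om))}\ge0.
$$
By (a), $\nu^{\om_0}_\om(B_n(\om))=e^{-I(\om)}\nu^u_{\sg\om}(B_{n-1}(\sg\om))$. Since $\nu^u_\om(B_0(\om))=1$, iteration gives
$$
-\log\nu^u_\om(B_n(\om))=\sum_{k<n}(I-w_{n-k})(\sg^k\om).
$$
By differentiation of measures, $w_n\to-\log m(\om_0|\cF_0,\xi)$ a.e. The covering lemma for intervals gives
$$
m\big(\om_0=e,\ \sup_nw_n>z\big)\le\min\{2e^{-z},m(\om_0=e)\}.
$$
As $H(\om_0)<\infty$, it follows that $\sup_nw_n$ is integrable. By Maker's ergodic theorem, $-\frac1n\log\nu^u_\om(B_n(\om))\to\delta^u\chi^u$. Since $\tau_n/n\to\chi^u$, exact dimensionality follows.

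Now write $\nu=\nu^u_\om$, $\delta=\delta^u$ and
$$
I_{k,L}(x)=-\frac1{L\log2}\log\frac{\nu(\cD_{k+L}(x))}{\nu(\cD_k(x))}\ge0.
$$
By exact dimensionality, $\frac1n\sum_{k<n}\int I_{k,L}\,d\nu\to\delta$ for each $L$. Fix $\ep>0$ and take $D,\gamma$ from Lemma \ref{stopping}. Let $\Omega$ be the set of $\om$ for which some set of $\nu^u_\om$-measure at least $1-\ep$ meets every interval of length $e^D2^{-L}$ in measure at most $2^{-(\delta-\ep)L}$. For large $L$ we have $m(\Omega)>1-\gamma$.

Let $t=k\log2$ satisfy the conditions of Lemma \ref{stopping}. The conditional law $\varrho$ of $\xi$ given $\cF_{j_t}$ is an affine copy of $\nu^u_{\sg^{j_t}\om}$, with ratio between $e^{-D}2^{-k}$ and $2^{-k}$. It meets at most $C$ intervals of $\cD_k$. These contain at most $C2^{(\delta-2\ep)L}$ intervals of $\cD_{k+L}$ on which $I_{k,L}<\delta-2\ep$. Hence $\varrho(I_{k,L}<\delta-2\ep)\le\ep+C2^{-\ep L}$. Averaging over the future, we get for a.e.\ past
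$$
\limsup_{n\to\infty}\frac1n\sum_{k<n}\nu(I_{k,L}<\delta-2\ep)\le2\ep+C2^{-\ep L}.
$$
Together with the convergence of the means, this yields
$$
\lim_{L\to\infty}\limsup_{n\to\infty}\frac1n\sum_{k<n}\int|I_{k,L}-\delta|\,d\nu=0.
$$
Finally, $H_{k,L}$ is the conditional mean of $I_{k,L}$ given $\cD_k$.
\end{proof}

\begin{lem}\label{product}
For all $\ep,\gamma>0$ there are $n_0$ and a set $\Omega$ with $m(\Omega)>1-\gamma$ such that the following holds. If $\sg^j\om,\sg^{-i}\om\in\Omega$ and $i+j\ge n_0$, then the conditional law of $(\xi\circ\sg^j,\eta\circ\sg^{-i})$ on the cylinder of $\om$ over $[-i,j)$ is within $\ep$ of $\nu^u_{\sg^j\om}\times\nu^s_{\sg^{-i}\om}$.
\end{lem}

\begin{proof}
Let $\Pi_n(\om)$ be the conditional law of $(\xi,\eta\circ\sg^{-n})$ given $\om_{[-n,0)}$, with marginals $\Pi^1_n$ and $\Pi^2_n$. The law in the statement is $\Pi_{i+j}(\sg^j\om)$. By martingale convergence, $\Pi^1_n(\om)\to\nu^u_\om$ and $\Pi^2_n(\sg^n\om)\to\nu^s_\om$ a.e.

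Fix $N$. The conditional mutual information of the blocks $\om_{[0,N)}$ and $\om_{[-n-N,-n)}$ given $\om_{[-n,0)}$ equals
$$
H(\om_{[0,N)}|\om_{[-n,0)})-H(\om_{[0,N)}|\om_{[-n-N,0)}).
$$
This is summable in $n$. By Pinsker's inequality, the total variation distance between the conditional law of the two blocks and the product of its marginals tends to $0$ a.e. Since $N$ is arbitrary and $\xi,\eta$ are uniformly continuous, the distance between $\Pi_n$ and $\Pi^1_n\times\Pi^2_n$ tends to $0$ a.e. Now apply Egorov's theorem to these three limits.
\end{proof}

\subsection{Decoupling the slope from the small scales}
For a bounded Borel function $A$ on $\Sg$ and a compactly supported Lipschitz function $\varphi$ on $\R$, put
\begin{equation}\label{Ahat}
\hat A(\om,s)=\sum_{j\in\Z}A(\sg^j\om)\varphi(\tau_j(\om)-s).
\end{equation}
This function is bounded, is uniformly Lipschitz in $s$, and satisfies $\hat A(\om,s)=\hat A(\sg^l\om,s-\tau_l(\om))$. Below, conditional expectations are computed with regular conditional probabilities, so they are also Lipschitz in $s$. The following martingale argument is related to that of \cite{DLe}.

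\begin{lem}\label{forget}
For each $N$, almost everywhere
$$
\lim_{s\to\infty}\Big(\E[\hat A(\cdot,s)|\cF_N]-\E[\hat A(\cdot,s)|\cF_0]\Big)=0.
$$
\end{lem}

\begin{proof}
For $l\ge0$ let $M_l(\cdot,s)=\E[\hat A(\cdot,s)|\cF_{l+1}]-\E[\hat A(\cdot,s)|\cF_l]$. Since $\tau_l$ is $\cF_l$-measurable,
\begin{equation}\label{covariance}
M_l(\om,s)=M_0(\sg^l\om,s-\tau_l(\om)).
\end{equation}
By orthogonality, $\sum_l\E M_l(\cdot,s)^2\le\|\hat A\|_\infty^2$. Put $W_S(\om)=\int_0^SM_0(\om,s)^2ds$. Integrating over $0\le s\le T$ and using \eqref{covariance}, we get
$$
\E\sum_{l\ge0:\ 0\le\tau_l\le T-S}W_S\circ\sg^l\le T\|\hat A\|_\infty^2.
$$
Divide by $T$ and let $T\to\infty$. Birkhoff's theorem and Fatou's lemma give $\E W_S\le\chi^u\|\hat A\|_\infty^2$ for every $S$. So $M_0(\om,\cdot)$ is square integrable on $(0,\infty)$ for a.e.\ $\om$. Being Lipschitz, it tends to $0$. By \eqref{covariance}, so does each $M_l(\om,\cdot)$.
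\end{proof}

Fix an observable $g$, and put
$$
\alpha=\min\{1,\delta^u+\delta^s\},\qquad\ell=\ell^u_g.
$$
Let $\kappa_\om$ be the conditional law of $\ell$ given the past, a measure on $[-\infty,\infty]$. Let $\cP$ be the space of probability measures on a compact interval containing the ranges of $\xi$ and $\eta$. Define points of $\cP\times\cP\times\R$ by
$$
z_{ji}(\om)=\big(\nu^u_{\sg^j\om},\ \nu^s_{\sg^{-i}\om},\ \tau_j(\om)-\tau'_i(\bar\om)\big),
$$
and measures by
$$
P_n^\om=\frac1n\sum_{i=1}^n\sum_{j\ge1}\delta_{z_{ji}(\om)},\qquad
Q_n=\int\delta_{(\ell(\om),\kappa_\om)}\times P_n^\om\,dm(\om).
$$
Their masses on each compact set are uniformly bounded. Limits of these measures are taken in the vague topology.

For $\ell\in\R$ and $z=(\nu_1,\nu_2,s)$, let $\varrho^\pm(\ell,z)$ be the image of $\nu_1\times\nu_2$ under $(x,y)\mapsto x\pm e^{\ell+s}y$. Call $(\ell,z)$ \emph{exceptional} if one of these two measures has upper pointwise dimension less than $\alpha$ on a set of positive measure.

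\begin{prop}\label{limits}
\emph{(a)} Let $Q$ be a limit point of $(Q_n)$. The set of $(\ell,\kappa,z)$ such that $\ell\in\R$, $\kappa(\{\ell\})=0$ and $(\ell,z)$ is exceptional has $Q$-measure zero.

\emph{(b)} If the system is balanced, then $P_n^\om$ converges for a.e.\ $\om$.
\end{prop}

\begin{proof}
(a) Consider the terms of $P_n^\om$ with $|s|\le D$. Each index $i$ and each index $j$ occurs in boundedly many of them. Since $\tau'_n/n\to\chi^s$, they all have $j\le Cn$ with probability tending to $1$. So the $\nu_1$- and $\nu_2$-marginals of $Q$ on $\{|s|\le D\}$ are dominated by multiples of the laws of $\nu^u_\om$ and $\nu^s_\om$. By Lemma \ref{fibers}, $\nu_1\times\nu_2$ has uniform entropy dimension $\delta^u+\delta^s$ for $Q$-a.e.\ $z$. By Theorem \ref{wu}, for such $z$ only countably many $\ell$ are exceptional.

It thus suffices to prove that, under $Q$, the conditional law of $\ell$ given $(\kappa,z)$ is $\kappa$. Take continuous functions $\psi,\Psi,A_1,A_2$ and a function $\varphi$ as in \eqref{Ahat}. We must show that
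\begin{equation}\label{test}
\int\Big(\psi(\ell)-\int\psi\,d\kappa\Big)\Psi(\kappa)A_1(\nu_1)A_2(\nu_2)\varphi(s)\,dQ_n\longrightarrow0.
\end{equation}
Put $c(\om)=(\psi(\ell(\om))-\int\psi\,d\kappa_\om)\Psi(\kappa_\om)$, so that $\E[c|\cF_0]=0$. Let $A(\om)=A_1(\nu^u_\om)$, $B(\om)=A_2(\nu^s_\om)$ and $s_i(\om)=\tau'_i(\bar\om)$. Up to $o(1)$, the integral in \eqref{test} equals
$$
\frac1n\sum_{i=1}^n\E\big[c\cdot(B\circ\sg^{-i})\cdot\hat A(\cdot,s_i)\big].
$$
With a small error, uniform in $i$, we may replace $c$ by $\E[c|\cF_N]$ and $B$ by $\E[B|\cF_N]$, for large $N$. Then $B\circ\sg^{-i}$ is $\cF_0$-measurable for $i\ge N$, and so is $s_i$. Hence the $i$-th term does not change if we replace $\hat A(\cdot,s_i)$ by
$$
\Big(\E[\hat A(\cdot,s)|\cF_N]-\E[\hat A(\cdot,s)|\cF_0]\Big)\Big|_{s=s_i}.
$$
As $s_i\to\infty$, this term tends to $0$ by Lemma \ref{forget}. This proves \eqref{test}.

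(b) By \eqref{balanced}, the last coordinate of $z_{ji}(\om)$ is
\begin{equation}\label{phase}
\tau_j(\om)+\tau_{-i}(\om)+\beta(\sg^{-i}\om)+\big(\Delta^u(\om)-\beta(\om)\big)+o(1)\qquad(i\to\infty).
\end{equation}
Consider the quotient of $\Sg\times\R$ by $(\om,s)\sim(\sg\om,s-\tau(\om))$, with the translation flow and the measure $m\times ds$. This is a suspension flow of finite measure. Indeed, for small $c_0>0$ the function $u=\inf_{n\ge0}(\tau_n-c_0n)$ is bounded and $\tau+u\circ\sg-u\ge c_0$.

Take $A,B,\varphi$ as in part (a), and a second function $\varphi'$ like $\varphi$. Both $\hat A$ and
$$
\hat B(\om,s)=\sum_{l\in\Z}B(\sg^l\om)\varphi'\big(\tau_l(\om)+\beta(\sg^l\om)-s\big)
$$
are bounded functions on the quotient. Apply Theorem \ref{bourgain} to the time-one map and use Fubini's theorem. We find that
$$
\frac1T\int_0^T\hat A(\om,s+t)\hat B(\om,s-t)\,dt
$$
converges for a.e.\ $(\om,s)$. These averages are uniformly Lipschitz in $s$, so they converge at $s=0$ for a.e.\ $\om$. For $s=0$ and $T=-\tau_{-n}(\om)\sim\chi^un$, the integral equals
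$$
\sum_{i=1}^n\sum_{j\ge1}A(\sg^j\om)B(\sg^{-i}\om)\,(\varphi*\varphi')\big(\tau_j+\tau_{-i}+\beta(\sg^{-i}\om)\big)+O(1).
$$
Letting $A_1,A_2,\varphi,\varphi'$ run through countable dense families and using \eqref{phase}, we obtain the convergence of $P_n^\om$.
\end{proof}

\subsection{The dimension of the image measure}
We can now prove the general result.

\begin{thm}\label{general}
Let $g$ be an observable on a Smale system, let $Y$ be the set of free points, and let $\alpha=\min\{1,\delta^u+\delta^s\}$. Let $\lambda$ be any probability measure on $\R$. Then:
\begin{itemize}
\item[(a)] For every $\ep>0$,
$$
\lim_{r\to0}m\big\{\om\in Y:\ d_\lambda(g(\pi\om),r)<\alpha-\ep\big\}=0.
$$
\item[(b)] If the system is balanced, then $\liminf_{r\to0}d_\lambda(g(\pi\om),r)\ge\alpha$ for a.e.\ $\om\in Y$.
\end{itemize}
\end{thm}

\begin{proof}
The hypotheses are symmetric under time reversal. So we may replace $Y$ by the set of transverse points that are not $u$-resonant. We may also assume $\alpha>0$. Fix $0<\ep<\alpha/2$.

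Take $D\ge1$ and $\gamma$ as in Lemma \ref{stopping}. Choose a compact set $\cK$ of pairs $(\ell,\kappa)$ with $\ell\in\R$ and $\kappa(\{\ell\})=0$, and enlarge $D$, so that the set
$$
Y'=\{\om:\ (\ell(\om),\kappa_\om)\in\cK,\ |dg(e^u(\om))|\ge1/D\}
$$
satisfies $m(Y\setminus Y')<\ep$.

\smallskip
\emph{Step 1: good scales.} For $t\in\N$, let $\cG_t$ be the $\sg$-algebra whose atoms are the cylinders over $[-i_t,j_t)$. These $\sg$-algebras increase with $t$. By Definition \ref{smale}, $g\circ\pi$ oscillates by $O(e^{-t})$ on each atom. So there are $K\ge1$ and $\cG_t$-measurable points $c_t\in e^{-t}\Z$ with $|c_t-g\circ\pi|\le Ke^{-t}$. The intervals $B_t=B(c_t,3Ke^{-t})$ decrease with $t$ and contain $B(g(\pi\om),e^{-t})$.

Choose $L_0$ with $\sum_{L\ge L_0}(6K+1)e^{-\ep L}\le\ep$, and let $L_1\ge L_0$. Call $t$ \emph{good} for $\om$ if
$$
\lambda(B_{t+L})\le e^{-(\alpha-2\ep)L}\lambda(B_t)\quad\text{for some integer }L\in[L_0,L_1].
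$$
Going from left to right, we can cover the good scales by disjoint intervals $[t,t+L)$ of this kind. Hence
$$
-\log\lambda\big(B(g(\pi\om),e^{-T})\big)\ge(\alpha-2\ep)\,\#\{t\le T:\ t\text{ is good}\}-O(L_1).
$$
The event that $t$ is good is $\cG_{t+L_1}$-measurable. Apply the law of large numbers for bounded martingale differences in each residue class modulo $L_1$. This gives, almost everywhere,
\begin{equation}\label{goodscales}
d_\lambda(g(\pi\om),e^{-T})\ge\frac{\alpha-2\ep}T\sum_{t\le T}m(t\text{ is good}\,|\,\cG_t)(\om)-o(1).
\end{equation}

\emph{Step 2: a criterion for good scales.} Put $K'=2KDe^D$. For a probability $\varrho$ on $\R$, define
$$
\Phi_{L_1}(\varrho)=\varrho\big\{x:\ \varrho(B(x,K'e^{-L}))<e^{-(\alpha-\ep)L}\text{ for some integer }L\in[L_0,L_1]\big\}.
$$
This function is translation invariant, lower semicontinuous in $\varrho$, and non-decreasing in $L_1$.

Let $\om\in Y'$, and suppose that $\tau_{j_t}(\om)\le t+D$. Put $p=dg(e^u(\om))\,a_{j_t}(\om)$, so that $|p|\ge e^{-t}/(De^D)$. Let $\varrho_t$ be the conditional law of $(g\circ\pi)/p$ on the $\cG_t$-atom of $\om$. We claim that
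\begin{equation}\label{criterion}
\Phi_{L_1}(\varrho_t)>1-\ep\quad\Longrightarrow\quad m(t\text{ is good}\,|\,\cG_t)(\om)\ge1-2\ep.
\end{equation}
Indeed, points with the same value of $c_{t+L}$ have values of $(g\circ\pi)/p$ within $K'e^{-L}$ of each other. So with conditional probability greater than $1-\ep$, there is $L\in[L_0,L_1]$ for which $c_{t+L}$ takes a value of conditional probability less than $e^{-(\alpha-\ep)L}$.

On the other hand, the possible intervals $B_{t+L}$ lie in $B_t$ and have multiplicity at most $6K+1$. So at most $(6K+1)e^{(\alpha-2\ep)L}$ values of $c_{t+L}$ give $\lambda(B_{t+L})>e^{-(\alpha-2\ep)L}\lambda(B_t)$. Both events occur for the same $L$ with conditional probability at most $\sum_{L\ge L_0}(6K+1)e^{-\ep L}\le\ep$. This proves \eqref{criterion}.

\smallskip
\emph{Step 3: linearization.} Write $i=i_t$ and $j=j_t$; both tend to infinity with $t$. Let $\om'$ lie in the $\cG_t$-atom of $\om$, and put $\om''=[\om,\om']$. Then $\om''$ agrees with $\om$ for $k<j$, and with $\om'$ for $k\ge-i$. By Definition \ref{smale},
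\begin{align*}
\pi(\om'')-\pi(\om)&=a_j(\om)\big(\xi(\sg^j\om'')-\xi(\sg^j\om)\big)\big(e^u(\om)+o(1)\big),\\
\pi(\om')-\pi(\om'')&=a'_i(\om'')\big(\eta(\sg^{-i}\om')-\eta(\sg^{-i}\om'')\big)\big(e^s(\om'')+o(1)\big).
\end{align*}
By (d) we have $a'_i(\om'')/a'_i(\om)\to1$. By uniform continuity, we may replace $\xi(\sg^j\om'')$ by $\xi(\sg^j\om')$, $\eta(\sg^{-i}\om'')$ by $\eta(\sg^{-i}\om)$, and $e^s(\om'')$ by $e^s(\om)$, with errors $o(1)$. Therefore, uniformly on the atom,
$$
g(\pi\om')=\mathrm{const}+p\,\xi(\sg^j\om')+q\,\eta(\sg^{-i}\om')+o(e^{-t}),\qquad q=dg(e^s(\om))\,a'_i(\om).
$$
Moreover $|q/p|=e^{\ell(\om)+s+o(1)}$, where $s$ is the last coordinate of $z_{ji}(\om)$.

Take $\Omega$ from Lemma \ref{product}, with $m(\Omega)>1-\gamma$ and with a tolerance that is small in terms of $L_1$, $D$ and $\cK$. Let $t$ be large and satisfy the conditions of Lemma \ref{stopping}. Then $|s|\le D':=D+C$, and a translate of $\varrho_t$ lies within $1/L_1$ of one of the measures $\varrho^\pm(\ell(\om),z_{ji}(\om))$.

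\smallskip
\emph{Step 4: conclusion.} Let $\cB_{L_1}$ be the set of $(\ell,\kappa,z)$ with $(\ell,\kappa)\in\cK$ and $|s|\le D'$, such that one of the measures $\varrho^\pm(\ell,z)$ is at distance at most $1/L_1$ from the set $\{\Phi_{L_1}\le1-\ep\}$. The sets $\cB_{L_1}$ are compact and decrease with $L_1$.

If $(\ell,z)$ is not exceptional, then $\Phi_{L_1}(\varrho^\pm(\ell,z))\to1$ as $L_1\to\infty$. By semicontinuity and monotonicity, $(\ell,\kappa,z)\notin\cB_{L_1}$ for large $L_1$. So Proposition \ref{limits}(a) gives, for every limit point $Q$ of $(Q_n)$,
\begin{equation}\label{small}
\lim_{L_1\to\infty}Q(\cB_{L_1})=0.
\end{equation}

Write $\cB_{L_1}^\om=\{z:(\ell(\om),\kappa_\om,z)\in\cB_{L_1}\}$. Choose $n=n(T)=\lceil CT\rceil$ so that $i_t\le n$ for $t\le T$. Among the scales that satisfy the conditions of Lemma \ref{stopping}, each pair $(j,i)$ occurs at most $D+1$ times. By Steps 2 and 3, a large scale of this kind has $m(t\text{ is good}\,|\,\cG_t)\ge1-2\ep$ unless $z_{ji}(\om)\in\cB^\om_{L_1}$. Now \eqref{goodscales} gives, for a.e.\ $\om\in Y'$,
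\begin{equation}\label{final}
d_\lambda(g(\pi\om),e^{-T})\ge\alpha-5\ep-C_DP_n^\om(\cB_{L_1}^\om)-o(1),
\end{equation}
where $C_D$ does not depend on $L_1$.

To prove (a), take any sequence $T\to\infty$ and pass to a subsequence along which $Q_n\to Q$. Then
$$
\limsup\int P_n^\om(\cB^\om_{L_1})\,dm=\limsup Q_n(\cB_{L_1})\le Q(\cB_{L_1}).
$$
So (a) follows from \eqref{small}, \eqref{final} and Markov's inequality, as $\ep$ is arbitrary.

In the balanced case, $P_n^\om\to P^\om$ a.e.\ by Proposition \ref{limits}(b). Hence $Q_n\to Q=\int\delta_{(\ell(\om),\kappa_\om)}\times P^\om\,dm$, and
$$
\limsup_{n\to\infty}P_n^\om(\cB^\om_{L_1})\le P^\om(\cB^\om_{L_1}).
$$
By \eqref{small}, the right side decreases to $0$ a.e.\ as $L_1\to\infty$. So \eqref{final} yields (b).
\end{proof}

The following lemma turns resonance into a differential equation.

\begin{lem}\label{derivative}
Assume $\delta^u>0$. Let $Z\subset\Sg$ be a Borel set and $R$ a $C^1$ function near $\pi(Z)$. Suppose that for each fixed past, $R\circ\pi$ takes countably many values on $Z$. Then $dR(e^u)=0$ a.e.\ on $Z$. The same holds with time reversed.
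\end{lem}

\begin{proof}
Condition on the past, and split $Z$ into countably many level sets of $R\circ\pi$. For a.e.\ $\om\in Z$, every neighborhood of $\om$ meets its level set in positive conditional measure. By Lemma \ref{fibers}, $\nu^u_\om$ has no atoms. So there are points $\om'\to\om$ with the same past, with $R(\pi\om')=R(\pi\om)$ and $\xi(\om')\ne\xi(\om)$. Now use (c).
\end{proof}

\section{The Natural Extension of the Gauss Map and the Doeblin--Lenstra Law}\label{gauss}

Let $G(x)=\{1/x\}$ be the Gauss map. Its natural extension is
$$
\tilde G(x,y)=\left(G(x),\frac1{\lfloor1/x\rfloor+y}\right).
$$
Let $\mu$ be an ergodic $G$-invariant probability on the irrationals of $(0,1)$. Denote by $h$ its entropy, by $\chi=\int\log|G'|\,d\mu$ its Lyapunov exponent, and by $\tilde\mu$ its $\tilde G$-invariant lift.

\begin{thm}\label{gaussthm}
Assume $\chi<\infty$. Let $g$ be a $C^3$ function near $[0,1]^2$ such that $g_xg_y\ne0$ $\tilde\mu$-a.e. Then $g_*\tilde\mu$ is exact dimensional, and
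$$
\HD(g_*\tilde\mu)=\min\{1,2h/\chi\}.
$$
\end{thm}

\begin{proof}
Take $\Sg=\N^\Z$ and $\pi=(x,y)$, with $x=[0;\om_0,\om_1,\ldots]$ and $y=[0;\om_{-1},\om_{-2},\ldots]$. Let $m$ correspond to $\tilde\mu$. Since $\chi<\infty$, we have $H(\om_0)<\infty$. Put
$$
\xi=\frac x{1+xy},\qquad\eta=\frac y{1+xy},\qquad e^u=(1+xy)^2\partial_x,\qquad e^s=(1+xy)^2\partial_y.
$$
Writing $(x_1,y_1)=\pi(\sg\om)$, we have
$$
\xi(\om)=\frac{y_1}{1+x_1y_1}=y_1-y_1^2\,\xi(\sg\om),\qquad\eta(\sg\om)=x-x^2\eta(\om).
$$
So this is a Smale system with $a(\om)=-y_1^2$ and $a'(\sg\om)=-x^2$. Since $x/y_1=(1+xy)/(1+x_1y_1)$, it is balanced at every point, with $\beta=2\log(1+xy)$. In particular $\chi^u=\chi^s=\chi$. As $\pi$ is injective, $\delta^u=\delta^s=h/\chi$.

By the Shannon--McMillan--Breiman theorem, each marginal of $\tilde\mu$ is carried by a set of packing dimension at most $h/\chi$. This gives the upper bound. It remains to treat $h>0$, and by Theorem \ref{general}(b) it suffices to show that a.e.\ point is free.

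Let $v=\log|g_y/g_x|$. Summing \eqref{balanced} gives $\Delta^u(\om)=\beta(\om)-\beta(\bar\om)$. Hence $\ell^u_g$ differs from $v-2\log(1+xy)$ by a function of $y$. Likewise $\ell^s_g$ differs from $-v-2\log(1+xy)$ by a function of $x$. Let $Z$ be the set of points that are both $u$- and $s$-resonant. By Lemma \ref{derivative}, a.e.\ on $Z$,
$$
v_x=\frac{2y}{1+xy},\qquad v_y=-\frac{2x}{1+xy}.
$$
By the same lemma, we may differentiate these identities a.e.\ on $Z$. The first gives $v_{xy}=2(1+xy)^{-2}$, and the second gives $v_{xy}=-2(1+xy)^{-2}$. Hence $m(Z)=0$.
\end{proof}

Let $\Theta(x,y)=x/(1+xy)$. Then $\Theta_n(x)=\Theta(\tilde G^n(x,0))$, and $\tilde G$ contracts the vertical fibers. So for $\mu$-a.e.\ $x$, the sequence $\Theta_n(x)$ is distributed according to
$$
\Lambda_\mu=\Theta_*\tilde\mu.
$$
For the Gauss measure this is the law conjectured by Doeblin and Lenstra and established in \cite{BJW}. For singular equilibrium measures see \cite{MU1}. Since $\Theta_x\Theta_y\ne0$ for $x>0$, Theorem \ref{gaussthm} gives:

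\begin{cor}\label{DL}
For every ergodic measure $\mu$ of the Gauss map with finite Lyapunov exponent, $\Lambda_\mu$ is exact dimensional, and
$$
\HD(\Lambda_\mu)=\min\{1,2h/\chi\}=\min\{1,2\,\HD(\mu)\}.
$$
\end{cor}

The next consequence needs no Markov property. It applies, for instance, to minimal sets.

\begin{cor}\label{sets}
Let $X\subset(0,1)$ be a non-empty compact set of irrationals with $G(X)\subset X$. Then the set of all accumulation points of the sequences $(\Theta_n(x))_n$, $x\in X$, has Hausdorff dimension $\min\{1,2\,\HD(X)\}$.
\end{cor}

\begin{proof}
By \cite{GP}, $X$ has box dimension $\HD(X)$ and carries an ergodic measure $\mu$ of that dimension. The set in question contains the support of $\Lambda_\mu$, which gives the lower bound.

This set is contained in $\Theta(X\times X')$, where $X'$ consists of the numbers $[0;b_1,b_2,\ldots]$ such that every word $b_n\ldots b_1$ occurs in $X$. The digits are bounded, and reversing a word does not change its denominator. So the upper box dimension of $X'$ is at most $\HD(X)$. This gives the upper bound.
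\end{proof}

\section{Observables of Surface Diffeomorphisms}\label{surfaces}

Let $f$ be a $C^2$ diffeomorphism of a closed surface $M$, and let $\mu$ be an ergodic measure with entropy $h>0$. Its Lyapunov exponents satisfy $\chi^-<0<\chi^+$. By Young's theorem \cite{Y}, $\mu$ is exact dimensional and
$$
\HD(\mu)=h\left(\frac1{\chi^+}-\frac1{\chi^-}\right).
$$

\subsection{Reduction to a Smale system}
We use the first return towers of Climenhaga, Luzzatto and Pesin \cite{CLP}. They provide an integer $T\ge1$ and a set $\Gamma$ of positive measure and small diameter, contained in a Pesin regular set, with two properties:
\begin{itemize}
\item For $z,z'\in\Gamma$, the local curves $V^u(z)$ and $V^s(z')$ meet in exactly one point, which belongs to $\Gamma$.
\item The first return map $F$ of $f^T$ to $\Gamma$ is Markov. Its domain is a countable disjoint union of sets $\Gamma_e$, $e\in E$, each a union of stable fibers $V^s\cap\Gamma$. On $\Gamma_e$ we have $F=f^{r(e)}$, and $F(\Gamma_e)$ is a union of unstable fibers.
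\end{itemize}

We also use the standard estimates on a regular set \cite{BP}. The local curves vary continuously in the $C^1$ topology and are uniformly transverse. The maps $f^n$ contract the curves $V^s$ at a uniform exponential rate. There is $\zeta>0$ such that, for $z,z'\in\Gamma$ on one stable curve and $*=u,s$,
\begin{equation}\label{distortion}
\left|\log\frac{\|Df^n|_{E^*(z)}\|}{\|Df^n|_{E^*(z')}\|}\right|\le C\,d(z,z')^\zeta\qquad(n\ge0).
\end{equation}
For $*=s$ this holds along the whole curve, with $E^s$ its tangent line, and the ratio converges uniformly as $n\to\infty$. The same statements hold for $f^{-1}$ and $V^u$.

Let $\Sg\subset E^\Z$ be the set of itineraries of complete $F$-orbits. Let $\pi$ be the injective map that assigns to an itinerary its point, read in a chart. Take an $f^T$-ergodic component of $\mu$ that charges $\Gamma$, restrict it to $\Gamma$ and normalize. This defines an ergodic measure $m$ on $\Sg$. Each $(f^n\circ\pi)_*m$ is absolutely continuous with respect to $\mu$, and $\mu$ is a countable sum of measures dominated by multiples of these.

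\begin{prop}\label{tower}
These data define a Smale system with $\delta^u=h/\chi^+$ and $\delta^s=-h/\chi^-$, in which
\begin{equation}\label{frames}
DF\,e^u(\om)=a(\om)^{-1}e^u(\sg\om),\qquad DF\,e^s(\om)=a'(\sg\om)\,e^s(\sg\om).
\end{equation}
It is balanced if $f$ preserves a smooth area near the support of $\mu$.
\end{prop}

\begin{proof}
By the Markov property, $\Sg$ is closed under $[\cdot,\cdot]$, and points with the same past lie on the same unstable curve. Orient the curves $V^u$ continuously. For $z\in V^u(\pi\om)$ put
$$
\rho(z)=\lim_{n\to\infty}\frac{\|Df^{-n}|_{T_zV^u}\|}{\|Df^{-n}|_{T_{\pi\bar\om}V^u}\|}.
$$
Let $\xi(\om)$ be the integral of $\rho$ with respect to signed arc length, from $\pi\bar\om$ to $\pi\om$. Let $e^u(\om)$ be the unit tangent vector of $V^u$ at $\pi\om$, divided by $\rho(\pi\om)$. The function $\rho$ is bounded above and below and is uniformly continuous, also in the curve. So $\xi$ and $e^u$ are uniformly continuous, and (c) holds.

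By the definition of $\rho$, the inverse branches of $F$ are affine in the coordinates $\xi$. This gives (a) and the first formula in \eqref{frames}, with
$$
|a(\om)|=\frac{\rho(\pi\om)}{\rho(\pi\sg\om)\,\|DF|_{E^u(\pi\om)}\|}.
$$
Hence $|a_n|\le C\theta^n$. The sign of $a$ is constant on each branch, by connectedness of the local curves. By \eqref{distortion} and its analogue for $f^{-1}$, the function $J=\log\|DF|_{E^u}\|$ oscillates by at most $C\theta^n$ on cylinders over $[-n,n]$, for some $\theta<1$. After increasing $\theta$, the same holds for
$$
\log\rho(\pi\om)=\sum_{k\ge1}\big(J(\sg^{-k}\bar\om)-J(\sg^{-k}\om)\big).
$$
This proves (b). Reversing time gives (d).

The return time $r(\om_0)$ is integrable by Kac's formula, so $\chi^u$ and $\chi^s$ are finite. To bound $H(\om_0)$, let $p_e$ be the point whose itinerary has the past of $\om^*$, and whose future is $e$ followed by the future of $\om^*$. The points $p_e$ are distinct and lie on $V^u(\pi\om^*)$, while the points $F(p_e)$ lie on $V^s(\pi\om^*)$.

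Suppose that $r(e)=r(e')=n$, and that $p_e,p_{e'}$ are closer than a small multiple of $\|Df\|^{-n}$. Then their images also lie on one local unstable curve, so they coincide and $e=e'$. Hence at most $C\|Df\|^n$ symbols have $r(e)=n$. As $r$ is integrable, $H(\om_0)<\infty$.

The values of $\delta^u$ and $\delta^s$ follow from the injectivity of $\pi$ and Abramov's formula. Finally, if $f$ preserves area, let $\beta$ be the logarithm of the area spanned by $e^u$ and $e^s$. Then \eqref{frames} gives \eqref{balanced}.
\end{proof}

\subsection{The cross-ratio criterion}
Let $g$ be a $C^2$ function from $M$ to the line or the circle. Put $g_n=g\circ f^n$ and $J_{k,l}=dg_k\wedge dg_l$. For $\mathbf n=(n_0<n_1<n_2<n_3)$, the function
$$
R_{\mathbf n}=\frac{J_{n_0,n_1}\,J_{n_2,n_3}}{J_{n_0,n_2}\,J_{n_1,n_3}}
$$
is the cross-ratio of the directions of the level curves of $g_{n_0},\ldots,g_{n_3}$. It depends only on $f$ and $g$. Related conditions on webs govern the Elekes--R\'onyai type projection theorems of \cite{RZ}.

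\begin{thm}\label{diffeo}
Let $\mu$ be an ergodic measure of positive entropy. Assume that $J_{0,n}\ne0$ $\mu$-a.e.\ for every $n\ge1$. Then at least one of the following holds.
\begin{itemize}
\item[(a)] The measure $g_*\mu$ has dimension $\min\{1,\HD(\mu)\}$ in probability. It is exact dimensional if $f$ preserves a smooth area near the support of $\mu$.
\item[(b)] There is an infinite set $\cN\subset\N$ such that, for every quadruple $\mathbf n$ from $\cN$, the differential $dR_{\mathbf n}$ vanishes on a set of positive $\mu$-measure.
\end{itemize}
\end{thm}

\begin{proof}
Suppose that $dg$ vanishes on $E^u$ on a set of positive measure. By recurrence, so do both $dg$ and $dg_n$ for some $n\ge1$, and then $J_{0,n}=0$ on a set of positive measure. The same applies to $E^s$. So each $g_n$ is transverse a.e.

Consider the system of Proposition \ref{tower}; circle valued observables are lifted near $\Gamma$. Suppose that for every $n\ge0$, almost every point is free for $g_n$. Then (a) follows from Theorem \ref{general}, applied to each $g_n$ with $\lambda=g_*\mu$, and from Young's theorem for the upper bound.

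Otherwise, for some $n$, the set $Z$ of points that are both $u$- and $s$-resonant for $g_n$ has positive measure. By the definition of $\Delta^u$, the difference $\Delta^u(\sg\om)-\Delta^u(\om)-\tau'(\sg\om)$ depends only on $(\om_l)_{l\le0}$. Together with \eqref{frames}, this shows that for every observable $g'$,
$$
\ell^u_{g'\circ f^{r(\om_0)}}(\om)-\ell^u_{g'}(\sg\om)\quad\text{depends only on }(\om_l)_{l\le0}.
$$
By time reversal, the corresponding difference for $\ell^s$ depends only on $(\om_l)_{l\ge0}$.

Put $n(k)=n+r(\om_0)+\dots+r(\om_{k-1})$, and let
$$
t_k(\om)=\frac{dg_{n(k)}(e^s(\om))}{dg_{n(k)}(e^u(\om))}.
$$
Suppose $\sg^k\om\in Z$, with $k\ge0$. There are countably many words $\om_0\ldots\om_{k-1}$. So, iterating the above, $t_ke^{-\Delta^u}$ belongs to a countable set that depends only on the past of $\om$. Likewise $t_ke^{\Delta^s}$ belongs to a countable set that depends only on the future.

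Let $k_0<k_1<k_2<k_3$ be four such times, and let $\mathbf n=(n(k_0),\ldots,n(k_3))$. Then
\begin{equation}\label{cross}
R_{\mathbf n}(\pi\om)=\frac{(t_{k_0}-t_{k_1})(t_{k_2}-t_{k_3})}{(t_{k_0}-t_{k_2})(t_{k_1}-t_{k_3})}.
\end{equation}
The factors $e^{-\Delta^u}$ and $e^{\Delta^s}$ cancel in this expression. By Lemma \ref{derivative} and its time reversal, $dR_{\mathbf n}$ vanishes on both $e^u$ and $e^s$ at almost every such point.

There are only countably many choices of the $k_l$ and of $\mathbf n$. Discard those that occur with probability zero. Then for a.e.\ $\om\in Z$, the set $\cN=\{n(k):\sg^k\om\in Z\}$ is infinite and satisfies (b).
\end{proof}

\begin{rem}
Alternative (b) is needed. Take an affine horseshoe equal to the square of the Cantor set of ratio $1/4$, its measure of maximal entropy $\mu$, and $g=x+y$. Then $\HD(\mu)=1$ and $\HD(g_*\mu)=3/4$. Here all the cross-ratios are locally constant near the horseshoe.
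\end{rem}

For analytic maps, (b) is very rigid. Call $\chi^+-\chi^-$ the \emph{Lyapunov gap} of a measure.

\begin{thm}\label{analytic}
Let $M$ be connected, and let $f$ and $g$ be real-analytic, with $dg\wedge d(g\circ f^n)\not\equiv0$ for all $n\ge1$. Assume that one of the following holds:
\begin{itemize}
\item[(i)] none of the functions $R_{\mathbf n}$ is constant;
\item[(ii)] $f$ has two ergodic measures of positive entropy with different Lyapunov gaps.
\end{itemize}
Then conclusion \emph{(a)} of Theorem \ref{diffeo} holds for every ergodic measure of positive entropy.
\end{thm}

\begin{proof}
Let $\mu$ be such a measure. By Lemma \ref{derivative} and Proposition \ref{tower}, the differential of a $C^1$ function vanishes $\mu$-a.e.\ on its zero set. Iterating, we see that an analytic function which vanishes on a set of positive $\mu$-measure is identically zero. So Theorem \ref{diffeo} applies. If its conclusion (a) fails, then $R_{\mathbf n}$ is a constant $c_{\mathbf n}$ for every quadruple from an infinite set $\cN$. This contradicts (i).

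Let $\mu'$ be any ergodic measure of positive entropy, with Lyapunov gap $\gamma'$. Let $t_k$ be the ratio of the values of $dg_k$ on unit vectors of $E^s$ and $E^u$. As in the previous proof, it is finite and non-zero $\mu'$-a.e. By Oseledets' theorem and the invariance of $\mu'$,
$$
\frac1{l-k}\log\left|\frac{t_l}{t_k}\right|\longrightarrow-\gamma'\quad\text{in $\mu'$-probability, as }l-k\to\infty.
$$
Choose quadruples from $\cN$ whose three gaps tend to infinity. The formula \eqref{cross} gives $R_{\mathbf n}=(t_{n_2}/t_{n_1})(1+o(1))$ in probability. Hence $\gamma'=-\lim(n_2-n_1)^{-1}\log|c_{\mathbf n}|$ does not depend on $\mu'$. This contradicts (ii).
\end{proof}

Condition (ii) holds, for instance, if $f$ has two homoclinically related saddles with different Lyapunov gaps.

\subsection{H\'enon maps and standard maps}
Consider the maps
$$
f(x,y)=(y,\ p(y)-bx).
$$
If $p$ is a real polynomial of degree at least $2$ and $b\ne0$, this is a H\'enon map of $\R^2$. If $p(y)=2y+K\sin y$ with $K\ne0$, and $b=1$, it is the standard map of $(\R/2\pi\Z)^2$.

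\begin{cor}\label{henon}
Let $f$ be any H\'enon map or standard map, and let $\mu$ be any ergodic probability measure of positive entropy. Then the distribution of the coordinate $x$ has dimension $\min\{1,\HD(\mu)\}$ in probability. If $|b|=1$, it is exact dimensional.
\end{cor}

\begin{proof}
Invariant probability measures of a H\'enon map are carried by the compact set of bounded orbits. The restriction of $f$ to a large disc extends to a smooth diffeomorphism of the sphere, so Theorem \ref{diffeo} applies. The proof of Theorem \ref{analytic}(i) uses analyticity only on $\R^2$. In both cases it therefore suffices to show, for $g=x$, that no $J_{k,l}$ vanishes identically and no $R_{\mathbf n}$ is constant.

The functions $x_n=g\circ f^n$ are entire on $\C^2$ and satisfy $x_{n+1}=p(x_n)-bx_{n-1}$. Put $V_n=p'(x_n)$. Then
$$
J_{k,k+1}=b^k\,dx\wedge dy,\qquad J_{k,l+1}=V_lJ_{k,l}-bJ_{k,l-1}.
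$$
Start from $(0,s)$ in the H\'enon case and from $(0,is)$ in the standard case, and let $s\to+\infty$. In the second case the orbit is purely imaginary. In both cases $|x_n|\to\infty$ and $|V_n|\to\infty$ for each $n\ge1$. Hence
$$
J_{k,l}=(1+o(1))\,b^k\prod_{k<n<l}V_n\ dx\wedge dy.
$$
In particular $J_{k,l}\not\equiv0$, and
$$
R_{\mathbf n}=(1+o(1))\,b^{\,n_2-n_1}\prod_{n_1\le n<n_2}\frac1{V_nV_{n+1}}.
$$
So $R_{\mathbf n}$ is non-zero for large $s$ and tends to $0$. It is therefore not constant on $\C^2$, nor on $\R^2$.
\end{proof}

\end{document}
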